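\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ot}{\otimes}
\newcommand{\io}{\iota}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\de}{\Delta}
\newcommand{\deop}{\Delta^{\mathrm{op}}}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\la}{\Lambda}
\newcommand{\te}{\theta}
\newcommand{\vfi}{\varphi}
\newcommand{\nab}{\nabla}
\newcommand{\nabt}{\tilde{\nabla}}
\newcommand{\St}{\tilde{S}}
\newcommand{\Jt}{\tilde{J}}
\newcommand{\Mh}{\hat{M}}
\newcommand{\Wh}{\hat{W}}
\newcommand{\Th}{\hat{T}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\tw}{\mathrm{m}}
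\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\begin{center}
{\Large\bf Haar weights for multiplicative unitaries\\[0.5ex] and double crossed products}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}\noindent
We prove that a multiplicative unitary generates a locally compact quantum group if and only if its two antipodes are closable. In particular, the quantum group of every manageable or modular multiplicative unitary has Haar weights. The theorem of Baaj and Vaes, that a double crossed product is a locally compact quantum group, becomes a special case, and it remains true when no Haar weights are assumed on the factors. In an appendix, we use a Fock space to construct the Radon-Nikodym derivative of a weight under an action, in the absence of invariant weights.
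\end{abstract}

\section{Introduction}

In this paper, we determine which \emph{multiplicative unitaries} give rise to a \emph{locally compact quantum group}. We show that the existence of Haar weights on a double crossed product, proved by Baaj and Vaes in \cite{BV}, is an instance of a general existence theorem whose hypotheses involve no weights at all.

There are two standard approaches to topological quantum groups. Baaj and Skandalis \cite{BS} start from a unitary $W$ satisfying the pentagonal equation. Woronowicz \cite{Wor1} showed that a \emph{manageable} $W$ yields a C$^*$-algebra with a comultiplication, an antipode with polar decomposition and a dual, and So{\l}tan and Woronowicz \cite{SW1} extended this to \emph{modular} $W$. The only missing ingredient is the Haar weight. Kustermans and Vaes \cite{KV1,KV2}, as well as Masuda, Nakagami and Woronowicz \cite{MNW}, take its existence as an axiom and deduce that the regular representation is manageable. Whether the first approach is more general than the second has remained an open problem, see e.g.\ \cite[Section 5.5]{VD}.

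Haar weights are known to exist for multiplicative unitaries of commutative, compact or discrete type \cite{BS}. In general, Woronowicz \cite{Wor2} gave a formula for an invariant weight, but this weight may be infinite on all non-zero positive elements; see also \cite{VVD}. So, the question has been settled one construction at a time: for bicrossed products in \cite{VV}, for double crossed products in \cite{BV}, for cocycle twists in \cite{DC} and, recently, for split real quantum Borel groups of classical type in \cite{DJM}. The double crossed product is typical. Baaj and Vaes first construct a multiplicative unitary $W_\tw$ and the polar decomposition of its antipode. They then obtain their main result, \cite[Theorem 5.3]{BV}, by modifying the Haar weights of the two factors, which requires a detailed study of the associated bicrossed product.

We show that the first of these two steps always suffices for the existence of Haar weights, and that even less is needed. Our main result, Theorem \ref{thm.main} below, says that \emph{a multiplicative unitary $W$ generates a locally compact (l.c.) quantum group if and only if the two antipodes}
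$$(\io \ot \om)(W) \mapsto (\io \ot \om)(W^*) \qquad\text{and}\qquad (\om \ot \io)(W^*) \mapsto (\om \ot \io)(W)$$
\emph{are well defined and $\si$-weakly closable}. We do not assume regularity, manageability or separability. In Corollary \ref{cor.modular}, we conclude that every modular multiplicative unitary has Haar weights, so that the two approaches describe the same quantum groups. In Theorem \ref{thm.double}, we obtain the double crossed product theorem without assuming Haar weights on the factors.

Let us explain the proof in the classical case, where it amounts to Mackey's theorem \cite{Mac} that a quasi-invariant measure on a standard Borel group $G$ is equivalent to an invariant one. The left and right translations of $G$ have Radon-Nikodym derivatives $D(g,p)$ and $E(p,q)$. Because $D$ is a cocycle and because left and right translations commute, the function $C = D^{-1}E$ satisfies $C(gp,q) = C(p,q) D(g,p)^{-1}$. Fixing $q$, we see that $D$ is a coboundary, and we can correct the measure.

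In the quantum setting, Radon-Nikodym derivatives were introduced by Yamanouchi \cite{Yam}. They were used in the appendix of \cite{BV} to produce Haar weights on certain subalgebras of a given l.c.\ quantum group, and we follow the plan of that proof. The difficulty is that these derivatives are defined, and their cocycle identities are proved, by means of dual weights on crossed products \cite{V}. These presuppose the Haar weights. Our starting point is that the formula for the Tomita operator of a dual weight, \cite[Lemma 3.11]{V}, only involves an operator implementing the antipode. We take this formula as a definition.

The paper is organized as follows. After the preliminaries of Section \ref{sec.prelim}, we show in Section \ref{sec.polar} that closable antipodes have a polar decomposition. In Section \ref{sec.rn}, we construct the Radon-Nikodym derivatives and prove the two cocycle identities. The main theorem is proved in Section \ref{sec.main} and applied to double crossed products in Section \ref{sec.double}. In Section \ref{sec.example}, we recall an example showing that some hypothesis on $W$ is needed.

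The modular theory that we need is developed in an appendix, Section \ref{sec.app}, which depends only on Section \ref{sec.prelim}. There, the crossed product is replaced by one of Shlyakhtenko's operator-valued semicircular systems \cite{Sh}.

\section{Preliminaries} \label{sec.prelim}

The symbol $\ot$ stands for the tensor product of Hilbert spaces or of von Neumann algebras. The corresponding flip maps are $\Si$ and $\chi$, and $\io$ is the identity map. Scalar products are linear in the first variable. We write $\om_{\xi,\eta}(x) = \ip{x\xi}{\eta}$ and $\bar\om(x) = \overline{\om(x^*)}$. Representations of von Neumann algebras are normal and unital.

\subsection{Closed involutions}

A \emph{closed involution} on a Hilbert space $H$ is a closed, densely defined, antilinear operator $T$ with $T = T^{-1}$. Its adjoint is determined by $\ip{T\mu}{\nu} = \ip{T^*\nu}{\mu}$. We always write its polar decomposition as $T = IQ^{1/2}$. Then $I^2=1$, $IQI = Q^{-1}$ and $T^* = ITI = IQ^{-1/2}$. The closed tensor product of two closed involutions is a closed involution. Its adjoint and its polar decomposition are the tensor products of those of the factors.

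\begin{definition}
An operator $Z \in \B(H \ot K)$ is called \emph{$T$-real} if
$$(\io \ot \bar\om)(Z) \, T \subset T \, (\io \ot \om)(Z) \quad\text{for all}\quad \om \in \B(K)_* \; .$$
\end{definition}

In that case, $\ip{(\io \ot \om)(Z)\mu}{T^*\nu} = \ip{\nu}{(\io \ot \bar\om)(Z)T\mu} = \ip{(\io \ot \om)(Z^*)\nu}{T\mu}$, so that
\begin{equation} \label{eq.real}
(\om_{\mu,T^*\nu} \ot \io)(Z) = (\om_{\nu,T\mu} \ot \io)(Z^*) \quad\text{for all}\quad \mu \in D(T), \ \nu \in D(T^*) \; .
\end{equation}

\subsection{Weights and conditional expectations} \label{sub.weights}

The following facts are standard, see \cite[Chapters VI--IX]{Tak}. Let $N$ be a von Neumann algebra in standard form on $L$, with modular conjugation $J$. A normal, semi-finite, faithful (n.s.f.) weight $\te$ has a GNS-map $\la_\te : \cN_\te \to L$, a modular operator $\nab_\te$ and a modular group $(\si^\te_t)$. Its Tomita algebra $\cT_\te$ is a $\si$-strong$^*$--norm core for $\la_\te$. If $x \in N$ and $\zeta \in L$ satisfy
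\begin{equation} \label{eq.leftbounded}
x J \la_\te(y) = JyJ \zeta \quad\text{for all}\quad y \in \cN_\te \; ,
\end{equation}
then $x \in \cN_\te$ and $\la_\te(x) = \zeta$. By Connes' theorem, every strongly continuous unitary $(\si^\te_t)$-cocycle $(v_t)$ is of the form $[D\vfi : D\te]_t$ for an n.s.f.\ weight $\vfi$, and then
\begin{equation} \label{eq.change}
\nab_\vfi^{it} = v_t \, Jv_tJ \, \nab_\te^{it} \; .
\end{equation}

Let $\EE : P \to N$ be a faithful normal conditional expectation. Then $L$ is a cyclic subspace of the standard Hilbert space of $P$, the compression of $p \in P$ to $L$ is $\EE(p)$, and the modular conjugation $J_P$ extends $J$. For every n.s.f.\ weight $\te$ on $N$, the GNS-map and the modular group of $\te\EE$ extend those of $\te$. Moreover, $[D\vfi\EE : D\te\EE]_t = [D\vfi : D\te]_t$.

\subsection{Locally compact quantum groups} \label{sub.lcqg}

A \emph{comultiplication} on a von Neumann algebra $N$ is a normal, unital $^*$-homomorphism $\de : N \to N \ot N$ with $(\de \ot \io)\de = (\io \ot \de)\de$. We write $\deop = \chi\de$. An n.s.f.\ weight $\vfi$ is \emph{left invariant} if $\vfi((\om \ot \io)\de(x)) = \om(1)\vfi(x)$ whenever $\om \in N_*^+$, $x \in N^+$ and $\vfi(x) < \infty$. Right invariance is left invariance for $\deop$. The pair $(N,\de)$ is a \emph{l.c.\ quantum group} if it has a left invariant and a right invariant n.s.f.\ weight \cite{KV2}.

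A l.c.\ quantum group has a dual $\hat N$ and a left regular representation $W_N \in N \ot \hat N$. The map $(\io \ot \om)(W_N) \mapsto (\io \ot \om)(W_N^*)$ extends to the antipode, which is $\si$-weakly closed. The left regular representation of the dual is $\Si W_N^* \Si$. We also need the following fact, which is observed after Definition 2.4 in \cite{BSV} and is used in this form in the appendix of \cite{BV}. If $N \subset \B(K)$ and if a unitary $X \in N \ot \B(K)$ satisfies $(\de \ot \io)(X) = X_{13}X_{23}$ and $\de(x) = X^*(1 \ot x)X$ for all $x \in N$, then $X = (\io \ot \hat\pi)(W_N)$ for a faithful representation $\hat\pi$ of $\hat N$.

\subsection{Multiplicative unitaries}

A unitary $W \in \B(K \ot K)$ is \emph{multiplicative} if $W_{12}W_{13}W_{23} = W_{23}W_{12}$. Then $\Wh = \Si W^* \Si$ is multiplicative as well.

\begin{notation}
We write $w(\om) = (\io \ot \om)(W)$ and
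$$\cA = \{ w(\om) \mid \om \in \B(K)_* \} \; , \qquad \cA_h = \{ w(\om) \mid \om = \bar\om \} \; .$$
We denote by $M$ the $\si$-weak closure of $\cA$, and by $\Mh$ that of $\{(\om \ot \io)(W) \mid \om \in \B(K)_*\}$.
\end{notation}

The pentagonal equation gives $w(\om)w(\om') = w(\om'')$, where $\om''(y) = (\om \ot \om')(W(y \ot 1)W^*)$. So, $\cA$ is an algebra and $\cA_h$ is a real subalgebra with $\cA = \cA_h + i\cA_h$. No non-zero vector is annihilated by $\cA$. Hence, if $M = M^*$, then $M$ is a von Neumann algebra and $W \in M \ot \B(K)$. In that case, we have a comultiplication on $M$ given by
$$\de(x) = W^*(1 \ot x)W \; , \qquad\text{and}\qquad (\de \ot \io)(W) = W_{13}W_{23} \; .$$

\section{Closable antipodes and their polar decomposition} \label{sec.polar}

Fix a multiplicative unitary $W$ on $K$.

\begin{definition}
The \emph{antipode of $W$ is closable} if the $\si$-weak closure of
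$$\{ ((\io \ot \om)(W), (\io \ot \om)(W^*)) \mid \om \in \B(K)_* \}$$
contains no pair $(0,y)$ with $y \neq 0$. We say that $W$ has \emph{closable antipodes} if this holds for both $W$ and $\Wh$.
\end{definition}

\begin{definition} \label{def.polar}
We call $W$ \emph{polar} if $M$ is a von Neumann algebra that carries an involutive $^*$-anti-automorphism $R$ and a $\si$-weakly continuous one-parameter group of automorphisms $(\tau_t)$ such that
\begin{itemize}
\item $R\tau_t = \tau_t R$, \ $\de\tau_t = (\tau_t \ot \tau_t)\de$ \ and \ $\de R = (R \ot R)\deop$;
\item $w(\om) \in D(\tau_{-i/2})$ and $R\tau_{-i/2}(w(\om)) = (\io \ot \om)(W^*)$ for all $\om \in \B(K)_*$.
\end{itemize}
A \emph{compatible representation} $(\pi,T)$ consists of a faithful representation $\pi$ of $M$ and a closed involution $T = IQ^{1/2}$ on the same Hilbert space, such that
$$Q^{it}\pi(x)Q^{-it} = \pi(\tau_t(x)) \quad\text{and}\quad I\pi(x)^*I = \pi(R(x)) \; .$$
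\end{definition}

For such a pair $(\pi,T)$, the usual description of an analytic generator shows that $\pi(y)T \subset T\pi(x)$ if and only if $x \in D(\tau_{-i/2})$ and $R\tau_{-i/2}(x) = y^*$. Since $w(\bar\om)^* = (\io \ot \om)(W^*)$, the second condition of Definition \ref{def.polar} says precisely that $(\pi \ot \io)(W)$ is $T$-real.

\begin{lemma} \label{lemma.T}
Suppose that $W$ has closable antipodes. Then $M$ and $\Mh$ are von Neumann algebras. There exist a faithful representation $\pi$ of $M$ and a closed involution $T$ such that $(\pi \ot \io)(W)$ is $T$-real.
\end{lemma}

\begin{proof}
We have $(\io \ot \om)(W) = 0$ if and only if $\om$ vanishes on $\Mh$, and $(\io \ot \om)(W^*) = 0$ if and only if $\om$ vanishes on $\Mh^*$. The first condition implies the second, so that $\Mh^* \subset \Mh$. Using $\Wh$, we get $M^* \subset M$.

Let $F$ be the set of all $\rho \in M_*$ that are real on $\cA_h$. We claim that $F$ separates the points of $M$. Suppose that $\rho(y) = 0$ for all $\rho \in F$. By the real Hahn-Banach theorem, there are nets in $\cA_h$ with $x_k \to y$ and $x'_k \to iy$ $\si$-weakly. Then $x_k + ix_k' \to 0$, while the antipode maps this element to $(x_k - ix_k')^*$, which tends to $2y^*$. So, $y = 0$.

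Take $\rho \in F$ and write $\rho = \om_{\xi,\eta}$ in the standard representation of $M$. Let $\cK$ be the closure of $\cA_h \xi$. It is a real subspace, invariant under $\cA_h$. The complex subspace $\cK_0 = \cK \cap i\cK$ is invariant under $\cA$ and hence under $M$. It is orthogonal to $\eta$, because $\ip{\cK}{\eta} \subset \R$. Put $H_\rho = \overline{M\xi} \ominus \cK_0$ and let $p \in M'$ be the projection onto $H_\rho$. Since $\xi - p\xi \in \cK_0$, we have $\rho = \om_{p\xi,p\eta}$.

The closed real subspace $\cK_\rho = \cK \cap H_\rho = p\cK$ is invariant under $\cA_h$. We have $\cK_\rho \cap i\cK_\rho = \{0\}$, and $\cK_\rho + i\cK_\rho$ is dense in $H_\rho$. So, $T_\rho(k + ik') = k - ik'$, with $k,k' \in \cK_\rho$, defines a closed involution on $H_\rho$. It satisfies $xT_\rho \subset T_\rho x$ for $x \in \cA_h$, and hence $w(\bar\om)T_\rho \subset T_\rho w(\om)$ for all $\om$. We take the direct sum over all $\rho \in F$. The resulting representation is faithful by our claim.
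\end{proof}

The next argument is modelled on the construction of the polar decomposition in \cite{KV1}. There, the two involutions come from the Haar weights.

\begin{proposition} \label{prop.polar}
A multiplicative unitary with closable antipodes is polar.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lemma.T} to $W$ and to $\Wh$. This gives $(\pi,T)$ and $(\hat\pi,\Th)$, with $\Th = \hat I \hat Q^{1/2}$. Put $X = (\pi \ot \hat\pi)(W)$ and $G = T \ot \Th$. The property of $\Th$ reads $(\bar\om \ot \io)(X^*)\Th \subset \Th(\om \ot \io)(X^*)$. Combining it with \eqref{eq.real}, we find for vectors in the appropriate domains that
\begin{align*}
\ip{X(\mu \ot \mu')}{T^*\nu \ot \Th^*\nu'} &= \ip{(\om_{\nu,T\mu} \ot \io)(X^*)\mu'}{\Th^*\nu'} = \ip{\nu'}{(\om_{T\mu,\nu} \ot \io)(X^*)\Th\mu'} \\
&= \ip{\nu \ot \nu'}{X^*(T\mu \ot \Th\mu')} \; .
\end{align*}
The algebraic tensor products of the domains are cores for $G$ and $G^*$. So, $X^*G \subset GX$. Because $G = G^{-1}$, taking inverses gives the opposite inclusion. Hence, $XGX = G$. By uniqueness of the polar decomposition,
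$$X(Q \ot \hat Q)X^* = Q \ot \hat Q \quad\text{and}\quad (I \ot \hat I)X^*(I \ot \hat I) = X \; .$$
Taking slices, we see that $\Ad Q^{it}$ and $x \mapsto Ix^*I$ preserve $\pi(M)$. They define $\tau_t$ and $R$, which commute because $I$ commutes with $Q^{it}$. In the same way, we get $\hat\tau_t$ and $\hat R$ on $\Mh$, and
$$(\tau_t \ot \hat\tau_t)(W) = W = (R \ot \hat R)(W) \; .$$
Applying $\tau_t \ot \tau_t \ot \hat\tau_t$ and $R \ot R \ot \hat R$ to $(\de \ot \io)(W) = W_{13}W_{23}$ and slicing the last leg, we obtain the first condition of Definition \ref{def.polar}. The second one holds because $(\pi \ot \io)(W)$ is $T$-real.
\end{proof}

\section{Radon-Nikodym derivatives without Haar weights} \label{sec.rn}

\begin{notation} \label{nota.fixed}
Throughout this section, $W$ is polar. We denote by $L$ the standard Hilbert space of $M$. We fix an arbitrary n.s.f.\ weight $\te$ on $M$ and write $\la$, $\nab$, $\si_t$ for $\la_\te$, $\nab_\te$, $\si^\te_t$.

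Let $H$ be a second copy of $L$. Let $Q^{it}$ and $I$ be the canonical implementations on $H$ of $\tau_t$ and of the antilinear automorphism $\vartheta(x) = R(x^*)$. By their uniqueness, $I^2 = 1$ and $I$ commutes with $Q^{it}$. So, $T = IQ^{1/2}$ makes $M \subset \B(H)$ into a compatible representation.
\end{notation}

The map $\vartheta$ is an antilinear isomorphism from $(M,\de)$ onto $(M,\deop)$. Let $c : K \to \overline K$ be the canonical anti-unitary, represent $M$ on $\overline K$ by $x \mapsto c\vartheta(x)c^{-1}$, and put $W' = (I \ot c)W(I \ot c)^{-1}$. Then $W'$ is a polar multiplicative unitary for $(M,\deop)$, with data $R$ and $(\tau_{-t})$, and $T^* = ITI$ is compatible for $W'$. So, whatever we prove for $(\de,W,T)$ also holds for $(\deop,W',T^*)$.

Let $(\pi,T)$ be any compatible representation and put $\al = (\pi \ot \io)\de$. This map is implemented by the $T$-real unitary $(\pi \ot \io)(W)$. By Theorem \ref{thm.fock} in the appendix, the closure of
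\begin{equation} \label{eq.S}
\al(x^*)(\mu \ot \la(y)) \mapsto \al(y^*)(T\mu \ot \la(x)) \; , \qquad x,y \in \cN_\te \; , \ \mu \in D(T) \; ,
\end{equation}
is a closed involution $\St = \Jt\nabt^{1/2}$.

\begin{lemma} \label{lemma.D}
There is a unique strongly$^*$ continuous family of unitaries $D_t \in M \ot M$ such that, for every compatible representation,
$$\nabt^{it} = (\pi \ot \io)(D_t) \, (Q^{it} \ot \nab^{it}) \; .$$
\end{lemma}

\begin{proof}
Let $m \in \pi(M)'$ be entire for $\Ad Q^{it}$ and write $m_z = Q^{iz}mQ^{-iz}$. Then $n = Im_{-i/2}I$ belongs to $\pi(M)'$ and $nT \subset Tm$. From \eqref{eq.S}, we get $(n \ot 1)\St \subset \St(m \ot 1)$. If we replace $m$ by $(m_{-i})^*$, then $n$ is replaced by $n^*$. Taking adjoints of the resulting inclusion gives $(m_{-i} \ot 1)\St^* \subset \St^*(n \ot 1)$. So, $(m_{-i} \ot 1)\nabt \subset \nabt(m \ot 1)$, and the same holds with $m_z$ in the place of $m$.

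If $\xi,\eta$ belong to a bounded spectral subspace of $\log\nabt$, the entire function
$$z \mapsto \ip{(m_z \ot 1)\nabt^{iz}\xi}{\nabt^{i\bar z}\eta}$$
is bounded on horizontal strips and has period $i$. So, it is constant, which means that $\nabt^{it}(m \ot 1)\nabt^{-it} = m_t \ot 1$. Hence, $\nabt^{it}(Q^{-it} \ot \nab^{-it})$ commutes with $\pi(M)' \ot 1$. By Theorem \ref{thm.fock}, it also commutes with $1 \ot M'$, and so it belongs to $\pi(M) \ot M$.

The direct sum of two compatible representations is compatible, and its operator $\St$ is the direct sum of the two given ones. So, the element $D_t \in M \ot M$ does not depend on $(\pi,T)$.
\end{proof}

We denote by $D_t^{\mathrm{op}}$ the corresponding element for $\deop$ and we put $E_t = \chi(D_t^{\mathrm{op}})$. From now on, we use the representation on $H$ of Notation \ref{nota.fixed} and we omit $\pi$.

\begin{lemma} \label{lemma.ergodic}
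If $x \in M$ satisfies $\de(x) = x \ot 1$ or $\de(x) = 1 \ot x$, then $x \in \C 1$.
\end{lemma}

\begin{proof}
Using $R$, it suffices to treat the first equation. Its solutions form a von Neumann algebra that is invariant under $(\tau_t)$. So, we may assume that $x$ is entire for $(\tau_t)$, and then $x^*$ preserves $D(T)$. For $y,z \in \cN_\te$ and $\mu \in D(T)$,
$$\de(z^*)(x^*\mu \ot \la(y)) = \de((xz)^*)(\mu \ot \la(y)) \; .$$
Apply $\St$ to both sides and let $y$ tend to $1$. We find $Tx^*\mu \ot \la(z) = T\mu \ot x\la(z)$ for all $z$. So, $x$ is scalar.
\end{proof}

To compare left and right translations, we put
$$\bH = H_1 \oplus H_2 \ \text{ with } \ H_1 = H_2 = H \; , \qquad \bT = T \oplus T^* \; , \qquad \al = \de \oplus \deop : M \to \B(\bH) \ot M \; .$$
The pair $(\al,\bT)$ is admissible in the sense of Definition \ref{def.admissible}. Write $\al^{(2)} = (\io \ot \al)\al$. Theorem \ref{thm.fock} describes the modular group of the closure $\St_2$ of
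\begin{equation} \label{eq.Stwo}
\al^{(2)}(x^*)\bigl(\mu \ot \al(z)(\nu \ot \la(y))\bigr) \mapsto \al^{(2)}(y^*)\bigl(\bT\nu \ot \al(z^*)(\bT\mu \ot \la(x))\bigr) \; ,
\end{equation}
where $x,y \in \cN_\te$, $z \in M$ and $\mu,\nu \in D(\bT)$. The essential point is that $z$ can be removed from this formula. This is where we use that the slices of $W$ are dense in $M$.

\begin{lemma} \label{lemma.core}
The vectors in \eqref{eq.Stwo} with $z = 1$ span a core for $\St_2$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the closure of the graph of the restriction of $\St_2$ to the span of these vectors. It is a closed real subspace and hence weakly closed. Fix $x,y,\mu,\nu$. We may assume that $\nu$ belongs to $H_1$ or to $H_2$. We treat $H_1$; for $H_2$, one uses $W'$ instead of $W$.

We have to show that the pair of vectors in \eqref{eq.Stwo} belongs to $\Gamma$. This pair is real linear in $z$ and continuous from the $\si$-weak to the weak topology. So, it suffices to consider $z = w(\om_{a,b})$ with $a,b \in K$. Take an orthonormal basis $(e_j)$ of $K$ and put
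$$u_j = w(\om_{e_j,b}) \; , \qquad u_j^\sharp = w(\om_{b,e_j}) \; , \qquad v_j = w(\om_{a,e_j}) \; .$$
Then $u_j^\sharp T \subset Tu_j$. For a finite set $F$ of indices, let $p_F$ be the projection onto the span of the $e_j$, $j \in F$. As $F$ increases, we have the following strong limits of bounded nets:
\begin{align*}
\sum_{j \in F} u_j \ot v_j &= (\io \ot \io \ot \om_{a,b})\bigl(W_{13}(1 \ot 1 \ot p_F)W_{23}\bigr) \to \de(z) \; , \\
\sum_{j \in F} \de(v_j^*)(u_j^\sharp \ot 1) &= (\io \ot \io \ot \om_{b,a})\bigl(W_{23}^*W_{13}^*(1 \ot 1 \ot p_F)W_{13}\bigr) \to 1 \ot z^* \; .
\end{align*}
By the first limit, the vectors
$$\xi_F = \sum_{j \in F} \al^{(2)}(x^*)\bigl(\mu \ot u_j\nu \ot \la(v_jy)\bigr)$$
converge to the left hand side of \eqref{eq.Stwo}. They belong to the proposed core. On $H_1 \ot \bH \ot L$, the map $\al^{(2)}$ equals $(\io \ot \al)\de$. So,
$$\St_2\xi_F = \al^{(2)}(y^*) \; (\io \ot \al)\Bigl(\sum_{j \in F} \de(v_j^*)(u_j^\sharp \ot 1)\Bigr) \; (T\nu \ot \bT\mu \ot \la(x)) \; .$$
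By the second limit, this converges to the right hand side of \eqref{eq.Stwo}.
\end{proof}

For l.c.\ quantum groups, the following identities are proved in the appendix of \cite{BV}, using bidual weights.

\begin{proposition} \label{prop.cocycle}
For all $t \in \R$, we have
\begin{align}
(\de \ot \io)(D_t) &= (\io \ot \de)(D_t) \, (1 \ot D_t) \; , \label{eq.cocycle} \\
(\de \ot \io)(E_t) \, (D_t \ot 1) &= (\io \ot \de)(D_t) \, (1 \ot E_t) \; . \label{eq.commute}
\end{align}
\end{proposition}

\begin{proof}
Put $\bT^{(2)} = \Si(\bT \ot \bT)$. By Lemma \ref{lemma.core}, $\St_2$ is the closure of
\begin{equation} \label{eq.simple}
\al^{(2)}(x^*)(\zeta \ot \la(y)) \mapsto \al^{(2)}(y^*)(\bT^{(2)}\zeta \ot \la(x)) \; , \qquad x,y \in \cN_\te \; , \ \zeta \in D(\bT^{(2)}) \; .
\end{equation}
Write $\nabt_2 = \St_2^*\St_2$. Theorem \ref{thm.fock} computes $\nabt_2^{it}$ in terms of $D_t \oplus D_t^{\mathrm{op}}$.

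The subspace $H_1 \ot H_1 \ot L$ reduces $\St_2$, and there $\al^{(2)} = (\de \ot \io)\de$. By the first condition of Definition \ref{def.polar}, $(\de,\Si(T \ot T))$ is a compatible representation of $M$ on $H \ot H$. Formula \eqref{eq.simple} is precisely \eqref{eq.S} for this representation. So, by Lemma \ref{lemma.D}, $\nabt_2^{it}$ restricts to $(\de \ot \io)(D_t)(Q^{it} \ot Q^{it} \ot \nab^{it})$. Comparing with Theorem \ref{thm.fock}, we get \eqref{eq.cocycle}.

The subspace $(H_1 \ot H_2 \oplus H_2 \ot H_1) \ot L$ also reduces $\St_2$. On its two summands, $\al^{(2)}$ is given by $(\io \ot \deop)\de$ and $(\io \ot \de)\deop$. By coassociativity, $\Si \ot 1$ intertwines these two representations. Since $\Si$ commutes with $\bT^{(2)}$, it follows from \eqref{eq.simple} that $\Si \ot 1$ commutes with $\St_2$ on this subspace, and hence with $\nabt_2^{it}$. The restrictions of $\nabt_2^{it}$ to the two summands are
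$$(\io \ot \deop)(D_t)(1 \ot D_t^{\mathrm{op}})(Q^{it} \ot Q^{-it} \ot \nab^{it}) \quad\text{and}\quad (\io \ot \de)(D_t^{\mathrm{op}})(1 \ot D_t)(Q^{-it} \ot Q^{it} \ot \nab^{it}) \; .$$
We conclude that
$$(\io \ot \deop)(D_t)(1 \ot D_t^{\mathrm{op}}) = (\chi \ot \io)\bigl((\io \ot \de)(D_t^{\mathrm{op}})(1 \ot D_t)\bigr) \; .$$
Applying $\io \ot \chi$, we arrive at \eqref{eq.commute}.
\end{proof}

\section{Multiplicative unitaries as locally compact quantum groups} \label{sec.main}

We first show that the Radon-Nikodym derivative is a coboundary. The argument that makes $c^*c$ scalar in the next proof is taken from the last proposition of \cite{BV}.

\begin{proposition} \label{prop.coboundary}
Let $W$ be polar and keep Notation \ref{nota.fixed}. There exists a strongly continuous unitary $(\si_t)$-cocycle $(v_t)$ in $M$ such that
$$\de(v_t)\nabt^{it} = Q^{it} \ot v_t\nab^{it} \quad\text{for all}\quad t \in \R \; .$$
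\end{proposition}

\begin{proof}
Put $C_t = D_t^*E_t$. By Proposition \ref{prop.cocycle},
$$(\de \ot \io)(C_t) = (1 \ot D_t^*)(\io \ot \de)(D_t^*) \; (\io \ot \de)(D_t)(1 \ot E_t)(D_t^* \ot 1) = (1 \ot C_t)(D_t^* \ot 1) \; .$$
So, all slices $(\io \ot \om)(C_t)$ belong to
$$X_t = \{ c \in M \mid \de(c)D_t = 1 \ot c \} = \{ c \in M \mid \de(c)\nabt^{it} = Q^{it} \ot c\nab^{it} \} \; .$$
Since $C_t$ is unitary, $X_t \neq \{0\}$.

Take $c,c' \in X_t$. Then $\de(c'c^*) = 1 \ot c'c^*$, so that $c'c^*$ is scalar by Lemma \ref{lemma.ergodic}. Further, $y = c^*c$ satisfies
$$\de(y) = D_t(1 \ot y)D_t^* = \nabt^{it}(1 \ot \si_{-t}(y))\nabt^{-it} \; .$$
By Theorem \ref{thm.fock}, $\nabt^{-it}\de(y)\nabt^{it} = \de(\si_{-t}(y))$. Hence, $\de(\si_{-t}(y)) = 1 \ot \si_{-t}(y)$, and $y$ is scalar as well. It follows that $X_t$ is one-dimensional and spanned by a unitary.

The second description of $X_t$ shows that $c\,\si_t(c') \in X_{t+s}$ for $c \in X_t$ and $c' \in X_s$. So, if $v$ is any unitary in $X_t$, the formula $\beta_t = \Ad(v\nab^{it})$ defines a one-parameter group of automorphisms of $\B(L)$. This group is $\si$-weakly continuous. Indeed, near a given $t_0$, we can take for $v$ the normalization of a strongly$^*$ continuous slice $(\io \ot \om)(C_t)$ that does not vanish at $t_0$. Hence, $\beta_t = \Ad u_t$ for a strongly continuous one-parameter group of unitaries $(u_t)$. Then $v_t = u_t\nab^{-it}$ belongs to $X_t$ and $v_{t+s} = v_t\si_t(v_s)$.
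\end{proof}

\begin{theorem} \label{thm.main}
For a multiplicative unitary $W$ on a Hilbert space $K$, the following statements are equivalent.
\begin{enumerate}
\item $W$ has closable antipodes.
\item $W$ is polar.
\item $M$ is a von Neumann algebra and $(M,\de)$ is a l.c.\ quantum group.
\item $W = (\pi \ot \hat\pi)(W_N)$, where $W_N$ is the left regular representation of a l.c.\ quantum group $N$ and $\pi$, $\hat\pi$ are faithful representations of $N$, $\hat N$ on $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $1 \Rightarrow 2$ is Proposition \ref{prop.polar}. The implication $3 \Rightarrow 4$ is the result of \cite{BSV} recalled in Section \ref{sub.lcqg}. The implication $4 \Rightarrow 1$ holds because the antipodes of $N$ and $\hat N$ are $\si$-weakly closed. It remains to prove $2 \Rightarrow 3$.

Take $(v_t)$ as in Proposition \ref{prop.coboundary} and let $\vfi$ be the n.s.f.\ weight with $[D\vfi : D\te]_t = v_t$. By the second part of Theorem \ref{thm.fock} and by \eqref{eq.change},
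$$\nabt_\vfi^{it} = (1 \ot Jv_tJ)\de(v_t)\nabt_\te^{it} = Q^{it} \ot \nab_\vfi^{it} \; .$$
We show that $\vfi$ is left invariant, by a computation similar to that of \cite[Proposition 5.2]{BV}. For the rest of the proof, $\la$, $\nab$, $\si_t$, $\St$ and $\nabt$ refer to $\vfi$. Define the unitary $U = \Jt(I \ot J)$.

Let $x,y \in \cT_\vfi$ and $\mu \in D(Q^{1/2})$, and put $\eta = \de(x)(\mu \ot \la(y))$. We have
$$\nabt^{it}\eta = \de(\si_t(x))(Q^{it}\mu \ot \nab^{it}\la(y)) \; ,$$
and by analytic continuation,
$$\nabt^{1/2}\eta = \de(\si_{-i/2}(x))(Q^{1/2}\mu \ot J\la(y^*)) \; .$$
On the other hand, $\Jt\de(y^*) = (1 \ot Jy^*J)\Jt$ and $\la(x^*) = J\la(\si_{-i/2}(x))$. So,
$$\nabt^{1/2}\eta = \Jt\St\eta = \Jt\de(y^*)(T\mu \ot \la(x^*)) = (1 \ot Jy^*J) \, U\bigl(Q^{1/2}\mu \ot \la(\si_{-i/2}(x))\bigr) \; .$$
Because $Q^{1/2}$ has dense range and $\cT_\vfi$ is a core for $\la$, we conclude that
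$$\de(x)(\mu \ot J\la(y)) = (1 \ot JyJ) \, U(\mu \ot \la(x)) \quad\text{for all}\quad x,y \in \cN_\vfi \; , \ \mu \in H \; .$$
Fix $x$ and $\mu$, and let $(f_k)$ be an orthonormal basis of $H$. By \eqref{eq.leftbounded}, the element $x_k = (\om_{\mu,f_k} \ot \io)\de(x)$ belongs to $\cN_\vfi$ and $\la(x_k) = (\om_{\mu,f_k} \ot \io)(U)\la(x)$. Hence,
$$\vfi\bigl((\om_{\mu,\mu} \ot \io)\de(x^*x)\bigr) = \sum_k \vfi(x_k^*x_k) = \|U(\mu \ot \la(x))\|^2 = \|\mu\|^2 \, \vfi(x^*x) \; .$$
Since $M$ is in standard form on $H$, every positive normal functional is of the form $\om_{\mu,\mu}$. So, $\vfi$ is left invariant. Because $\de R = (R \ot R)\deop$, the weight $\vfi R$ is right invariant.
\end{proof}

Recall from \cite{SW1} that a multiplicative unitary $W$ on a separable Hilbert space $K$ is \emph{modular} if there are strictly positive, self-adjoint operators $Q_1,Q_2$ on $K$ and a unitary $\widetilde W$ on $\overline K \ot K$ such that $W$ commutes with $Q_1 \ot Q_2$ and
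$$\ip{W(\xi \ot \eta)}{\xi' \ot \eta'} = \ip{\widetilde W(\overline{\xi'} \ot Q_2^{-1}\eta)}{\overline\xi \ot Q_2\eta'}$$
for all $\xi,\xi' \in K$, $\eta \in D(Q_2^{-1})$ and $\eta' \in D(Q_2)$. It is \emph{manageable} if one can take $Q_1 = Q_2$.

\begin{corollary} \label{cor.modular}
If $W$ is a modular multiplicative unitary, both legs of $W$ generate l.c.\ quantum groups, and these are each other's duals. In particular, every quantum group in the sense of \cite{Wor1,SW1} has left and right Haar weights.
\end{corollary}

\begin{proof}
We use \cite[Theorem 1.5]{Wor1} and \cite[Theorem 2.3]{SW1}, see also \cite[Section 2]{SW2}. The norm closure of the slices $(\om \ot \io)(W)$ is a C$^*$-algebra, and the map $(\om \ot \io)(W) \mapsto (\om \ot \io)(W^*)$ is a restriction of $R_2\gamma_{i/2}$. Here, $\gamma_t = \Ad Q_2^{2it}$, and $R_2$ is a $\si$-weakly continuous, involutive anti-automorphism of this C$^*$-algebra. Both $R_2$ and $\gamma_t$ extend normally to $\Mh$, where $\gamma_{i/2}$ is injective and $\si$-weakly closed. So, the antipode of $\Wh$ is closable. By \cite[Proposition 2.2]{SW1}, $\Wh$ is modular, and hence the antipode of $W$ is closable as well. Statement 4 of Theorem \ref{thm.main} now gives the result.
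\end{proof}

\section{Double crossed products} \label{sec.double}

Let $(M_1,\de_1)$ and $(M_2,\de_2)$ be von Neumann algebras with a comultiplication. As in \cite{VV,BV}, a \emph{matching} is a faithful, normal, unital $^*$-endomorphism $\tw$ of $M_1 \ot M_2$ satisfying
$$(\de_1 \ot \io)\tw = \tw_{23}\tw_{13}(\de_1 \ot \io) \quad\text{and}\quad (\io \ot \de_2)\tw = \tw_{13}\tw_{12}(\io \ot \de_2) \; .$$
The \emph{double crossed product} is $M_\tw = M_1 \ot M_2$ with $\de_\tw = (\io \ot \chi\tw \ot \io)(\deop_1 \ot \de_2)$.

\begin{theorem} \label{thm.double}
Suppose that $(M_1,\de_1)$ and $(M_2,\de_2)$ are generated by multiplicative unitaries with closable antipodes, for instance by modular ones. Then $(M_\tw,\de_\tw)$ is a l.c.\ quantum group for every matching $\tw$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm.main}, both factors are l.c.\ quantum groups. At this point, we could invoke \cite[Theorem 5.3]{BV}. We show instead that the existence of the Haar weights is a second application of Theorem \ref{thm.main}, for which only Section 3 of \cite{BV} is needed.

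Denote by $R_i$ and $(\tau^i_t)$ the unitary antipodes and scaling groups of the factors. Put $\tau_t = \tau^1_{-t} \ot \tau^2_t$ and $R = (R_1 \ot R_2)\tw$. Proposition 3.5 and Lemma 3.6 of \cite{BV} state the following. There is a multiplicative unitary $W_\tw$ implementing $\de_\tw$. The map $\tw$ is an automorphism, it commutes with $\tau_t$, and $\tw(R_1 \ot R_2) = (R_1 \ot R_2)\tw^{-1}$. The slices $(\io \ot \om)(W_\tw)$ form a core for $\tau_{-i/2}$, and $R\tau_{-i/2}$ maps them to $(\io \ot \om)(W_\tw^*)$.

So, $R$ is an involutive anti-automorphism commuting with $\tau_t$, and $\de_\tw\tau_t = (\tau_t \ot \tau_t)\de_\tw$. The matching identities give
$$(\de_1 \ot \deop_2)\tw = \tw_{23}\tw_{13}\tw_{24}\tw_{14}(\de_1 \ot \deop_2) \; ,$$
and therefore
$$\de_\tw R = (R \ot R)\,\chi_{23}\tw_{14}(\de_1 \ot \deop_2) = (R \ot R)\deop_\tw \; .$$
Hence, $W_\tw$ is polar and Theorem \ref{thm.main} applies.
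\end{proof}

Our argument does not compute the Haar weights. Since the factors turn out to be l.c.\ quantum groups, the explicit formulas of \cite[Theorem 5.3]{BV} hold in the setting of Theorem \ref{thm.double}. By Theorem \ref{thm.main}, the closability hypothesis is also necessary for the factors to be l.c.\ quantum groups.

The same reasoning applies to other product constructions, including those in which a factor is not a quantum group. Roy \cite{Roy} constructs modular multiplicative unitaries for the generalized Drinfeld doubles of quantum groups without Haar weights. Meyer, Roy and Woronowicz \cite{MRW} construct a manageable multiplicative unitary for the semidirect product of a manageable multiplicative unitary with a manageable braided multiplicative unitary over it. So, Corollary \ref{cor.modular} gives the following result.

\begin{corollary}
The generalized Drinfeld doubles of \cite{Roy} and the semidirect products of \cite{MRW} are l.c.\ quantum groups.
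\end{corollary}

\section{Example: a multiplicative unitary without antipode} \label{sec.example}

The pentagonal equation alone does not imply the conditions of Theorem \ref{thm.main}. To see this, we use a well known solution related to the dilogarithm, see \cite{KS}. For $x,y \in (0,1)$, put
$$x * y = \frac{y(1-x)}{1-xy} \qquad\text{and}\qquad v(x,y) = (xy, x * y) \; .$$
Then $v$ is a diffeomorphism of $(0,1)^2$: the equation $v(x,y) = (a,b)$ has the unique solution $y = a + b - ab$, $x = a/y$. One checks that
$$v_{23}v_{13}v_{12}(x,y,z) = (xyz, \, x * (yz), \, y * z) = v_{12}v_{23}(x,y,z) \; .$$
So, $W\xi = |\det dv|^{1/2} \, \xi \circ v$ is a multiplicative unitary on $L^2(0,1) \ot L^2(0,1)$.

Let $p$ be the characteristic function of $(1/2,1)$. Then $W(p \ot 1)W^*$ is the characteristic function of $\{xy > 1/2\}$, which is strictly smaller than $p \ot 1$. Hence, the range of $p$ is invariant under $M$, but $p$ does not commute with $M$. It follows that $M \neq M^*$, so that the antipode of $\Wh$ is not even well defined.

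We do not know whether the antipodes are automatically closable as soon as they are well defined, that is, as soon as $M$ and $\Mh$ are self-adjoint. In particular, we do not settle the case of the regular multiplicative unitaries of \cite{BS}. By Theorem \ref{thm.main}, closability is the only possible obstruction to the existence of their Haar weights.

\section{Appendix: Radon-Nikodym derivatives from a Fock space} \label{sec.app}

The algebra $P$ below is an operator-valued semicircular system in the sense of \cite{Sh}. The modular theory of such systems is studied in \cite{GY,Wir}, starting from a bimodule whose modular group is given. In our situation, this modular group has to be constructed, and we give full details.

Let $N$ be a von Neumann algebra in standard form on $L$. Let $T = IQ^{1/2}$ be a closed involution on a Hilbert space $H$, and let $\al : N \to \B(H) \ot N$ be a normal, unital $^*$-homomorphism.

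\begin{definition} \label{def.admissible}
The pair $(\al,T)$ is \emph{admissible} if there are a faithful representation of $N$ on a Hilbert space $K$ and a $T$-real unitary $Z \in \B(H \ot K)$ such that $\al(x) = Z^*(1 \ot x)Z$ for all $x \in N$.
\end{definition}

Any two faithful representations of $N$ become unitarily equivalent after amplification. So, the direct sum of two admissible pairs is admissible.

\begin{theorem} \label{thm.fock}
Let $(\al,T)$ be admissible and let $\te$ be an n.s.f.\ weight on $N$. Below, $x,y \in \cN_\te$, $z \in N$ and $\mu,\nu \in D(T)$.
\begin{enumerate}
\item The formula
$$\al(x^*)(\mu \ot \la_\te(y)) \mapsto \al(y^*)(T\mu \ot \la_\te(x))$$
defines a closable antilinear operator on $H \ot L$. Its closure is a closed involution $\St = \Jt\nabt_\te^{1/2}$, where $\Jt$ does not depend on $\te$. We have
$$\Jt\al(z)\Jt = 1 \ot JzJ \; , \qquad \nabt_\te^{it}\al(z)\nabt_\te^{-it} = \al(\si^\te_t(z)) \; ,$$
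and $D_t := \nabt_\te^{it}(Q^{-it} \ot \nab_\te^{-it})$ belongs to $\B(H) \ot N$.
\item If $\vfi$ is an n.s.f.\ weight with $[D\vfi : D\te]_t = v_t$, then $\nabt_\vfi^{it} = (1 \ot Jv_tJ)\,\al(v_t)\,\nabt_\te^{it}$.
\item Write $\al^{(2)} = (\io \ot \al)\al$. The formula
$$\al^{(2)}(x^*)\bigl(\mu \ot \al(z)(\nu \ot \la_\te(y))\bigr) \mapsto \al^{(2)}(y^*)\bigl(T\nu \ot \al(z^*)(T\mu \ot \la_\te(x))\bigr)$$
defines a closable antilinear operator on $H \ot H \ot L$. Its closure $\St_2$ satisfies
$$(\St_2^*\St_2)^{it} = (\io \ot \al)(D_t) \, (1 \ot D_t) \, (Q^{it} \ot Q^{it} \ot \nab_\te^{it}) \; .$$
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\cF_n = H^{\ot n} \ot L$ and $\cF = \bigoplus_{n \geq 0}\cF_n$, and let $e$ be the projection onto $\cF_0 = L$. Represent $N$ on $\cF$ by $\pi = \bigoplus_n \al^{(n)}$, where $\al^{(0)} = \io$ and
$$\al^{(n+1)} = (\io \ot \al^{(n)})\al = (\io^{\ot n} \ot \al)\al^{(n)} \; .$$
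For $\mu \in H$, put $\ell(\mu)\zeta = \mu \ot \zeta$. Then
\begin{equation} \label{eq.contract}
\ell(\nu)^*\pi(z)\ell(\mu) = \pi\bigl((\om_{\mu,\nu} \ot \io)\al(z)\bigr) \; .
\end{equation}
For $\mu \in D(T)$, put $s(\mu) = \ell(\mu) + \ell(T\mu)^*$, so that $s(\mu)^* = s(T\mu)$. Let $P_0$ be the $^*$-algebra generated by $\pi(N)$ and all $s(\mu)$, and let $P = P_0''$. The algebra $P$ commutes with the action $1 \ot N'$ on the last tensor factor. So, $\EE(p) = ep|_L$ belongs to $N$. When $N$ is identified with $\pi(N)$, the map $\EE$ is a normal conditional expectation.

\medskip\noindent\emph{Step 1: $\EE$ is faithful.}
Let $a,b : L \to K$ be bounded $N$-linear maps and let $\nu \in D(T^*)$. Define $r,r^\flat : L \to H \ot L$ by
$$r\zeta = (1 \ot a^*)Z^*(\nu \ot b\zeta) \; , \qquad r^\flat\zeta = (1 \ot b^*)Z^*(T^*\nu \ot a\zeta) \; .$$
We have $rz = \al(z)r$ for $z \in N$. Hence,
\begin{equation} \label{eq.intertwine}
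(1 \ot r)X = (\io \ot \al)(X)(1 \ot r) \quad\text{for all}\quad X \in \B(H^{\ot n}) \ot N \; .
\end{equation}
The same holds for $r^\flat$. As $a,b,\nu$ vary, the ranges of the operators $r$ span a dense subspace of $H \ot L$. Indeed, $Z$ is unitary, the ranges of the maps $b$ are total in $K$, and those of the maps $a^*$ are total in $L$.

Let $\mathbf r$ be the operator on $\cF$ given by $1 \ot r : \cF_n \to \cF_{n+1}$. Define $\mathbf r^\flat$ in the same way and put $d = \mathbf r + (\mathbf r^\flat)^*$. By \eqref{eq.intertwine}, $d$ commutes with $\pi(N)$. The operators $\mathbf r$ and $\mathbf r^\flat$ commute with every $\ell(\mu)$, and they commute with $\ell(\mu)^*$ on $\cF_n$ for $n \geq 1$. Therefore,
\begin{align*}
[s(\mu),d] &= \bigl(\ell(T\mu)^*r - (\ell(\mu)^*r^\flat)^*\bigr)e \\
&= a^*\bigl((\om_{\nu,T\mu} \ot \io)(Z^*) - (\om_{\mu,T^*\nu} \ot \io)(Z)\bigr)b \, e = 0 \; ,
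\end{align*}
by \eqref{eq.real}. So, $d \in P'$. For $\zeta \in \cF_n$, the vector $d\zeta$ equals $(1 \ot r)\zeta$ modulo $\cF_{n-1}$. By induction, $P'L$ is total in $\cF$. If $p \in P$ and $\EE(p^*p) = 0$, then $p$ vanishes on $L$, hence on $P'L$, and $p = 0$.

\medskip\noindent\emph{Step 2: Wick words.}
For $z_0,\ldots,z_n \in N$ and $\mu_1,\ldots,\mu_n \in D(T)$, define
\begin{multline*}
[z_0,\mu_1,z_1,\ldots,\mu_n,z_n] \\ = \sum_{k=0}^n \pi(z_0)\ell(\mu_1)\pi(z_1)\cdots\ell(\mu_k)\pi(z_k) \; \ell(T\mu_{k+1})^*\pi(z_{k+1})\cdots\ell(T\mu_n)^*\pi(z_n) \; .
\end{multline*}
The adjoint of this word is $[z_n^*,T\mu_n,\ldots,T\mu_1,z_0^*]$. On $L$, only the term $k = n$ survives. By \eqref{eq.contract},
$$s(\mu)[z_0,\mu_1,z_1,\ldots,z_n] = [1,\mu,z_0,\mu_1,\ldots,z_n] + [z'z_1,\mu_2,\ldots,z_n] \; ,$$
where $z' = (\om_{\mu_1,T\mu} \ot \io)\al(z_0)$, and where the last term is absent if $n = 0$. By induction, $P_0$ is the linear span of the Wick words. In particular, $L$ is cyclic for $P$.

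By Section \ref{sub.weights}, we can now identify $\cF$ with the standard Hilbert space of $P$. This identification does not depend on $\te$, and $\la_{\te\EE}(p\pi(y)) = p\la_\te(y)$ for $p \in P$ and $y \in \cN_\te$. Let $S_P = J_P\nab_P^{1/2}$ be the Tomita operator of $\te\EE$.

\medskip\noindent\emph{Step 3: proof of 1 and 2.}
We claim that $S_P$ is the closure of
\begin{equation} \label{eq.SP}
\pi(x^*)p\la_\te(y) \mapsto \pi(y^*)p^*\la_\te(x) \; , \qquad p \in P_0 \; , \ x,y \in \cN_\te \; .
\end{equation}
It is clear that $S_P$ extends this map. By Kaplansky's density theorem, the closure of \eqref{eq.SP} contains the same formula for all $p \in P$. Take a bounded net $(x_k)$ in $\cT_\te$ such that $x_k$ and $\si^\te_{i/2}(x_k)$ tend to $1$ strongly$^*$ and boundedly. For $q \in \cN_{\te\EE} \cap \cN_{\te\EE}^*$,
$$\la_{\te\EE}(\pi(x_k^*)q\pi(x_k)) = \pi(x_k^*) \, J_P\pi(\si^\te_{i/2}(x_k))^*J_P \, \la_{\te\EE}(q) \to \la_{\te\EE}(q) \; ,$$
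and the same holds for $q^*$. This proves the claim.

If $p$ is a Wick word of length $n$, both sides of \eqref{eq.SP} belong to $\cF_n$. So, $S_P$ is the direct sum of closed involutions on the spaces $\cF_n$, and the $n$-th one is the closure of \eqref{eq.SP} for words of length $n$. For $n = 0$, this is the Tomita operator of $\te$. For $n = 1$ and $n = 2$, we absorb $z_0$ and $z_n$ into $x$ and $y$, and we find the operators $\St$ and $\St_2$ of the statement. In particular, $J_P$ and $\nab_P^{it}$ preserve every $\cF_n$, and they restrict to $\Jt$ and $\nabt_\te^{it}$ on $\cF_1$.

The operators $J_P\pi(z)J_P$ and $1 \ot JzJ$ commute with $P$ and agree on the cyclic subspace $L$. So, they are equal. Moreover, $\nab_P^{it}$ implements $\si^\te_t$ on $\pi(N)$. This gives the two formulas in 1. They imply that $\nabt_\te^{it}$ and $Q^{it} \ot \nab_\te^{it}$ implement the same automorphism of $1 \ot N'$, so that $D_t \in \B(H) \ot N$. Statement 2 is the restriction to $\cF_1$ of \eqref{eq.change} for the weights $\vfi\EE$ and $\te\EE$.

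\medskip\noindent\emph{Step 4: proof of 3.}
Fix $t \in \R$ and $\mu \in D(T)$, and put $c = \nab_P^{it}\ell(\mu)\nab_P^{-it}$. By Tomita's theorem, $\nab_P^{it}s(\mu)\nab_P^{-it}$ belongs to $P$, and so it commutes with every operator $d$ of Step 1. It is the sum of $c$, which raises the degree by one, and of an operator lowering the degree by one. The part of the commutator that raises the degree by two gives $c\mathbf r = \mathbf r c$.

For $\zeta \in L$, we have $c\zeta = \nabt_\te^{it}(\mu \ot \nab_\te^{-it}\zeta) = D_t(Q^{it}\mu \ot \zeta)$. Using \eqref{eq.intertwine}, we get
$$c(r\zeta) = (1 \ot r)D_t(Q^{it}\mu \ot \zeta) = (\io \ot \al)(D_t)(Q^{it}\mu \ot r\zeta) \; .$$
The vectors $r\zeta$ are total in $\cF_1$. So, for every $\eta \in \cF_1$,
$$\nab_P^{it}(\mu \ot \eta) = c \, \nabt_\te^{it}\eta = (\io \ot \al)(D_t)(Q^{it}\mu \ot \nabt_\te^{it}\eta) \; .$$
Since $\nabt_\te^{it} = D_t(Q^{it} \ot \nab_\te^{it})$, this is the formula in 3.
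\end{proof}

\end{document}
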